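# A stratifiable space with a countable Pytkeev network that is not M₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a stratifiable space that has a countable Pytkeev network but no σ-closure-preserving π-base. Thus Ceder's M₃ ⇒ M₁ problem has a negative answer, even for ℵ₀-spaces with the strong Pytkeev property. We also show that the standard candidate for a counterexample, $C_k(\omega^\omega)$, is hereditarily M₁.

## 1. Introduction

A family of sets is *closure-preserving* if, for every subfamily, the closure of the union is the union of the closures. A regular T₁-space is M₁ if it has a σ-closure-preserving base. It is M₂ if it has a σ-closure-preserving *quasi-base*, that is, a family of not necessarily open sets containing a neighbourhood base at each point.

Ceder [4] introduced these classes in 1961, together with the M₃, or stratifiable, spaces. He proved M₁ ⇒ M₂ ⇒ M₃ and asked whether the implications reverse. Gruenhage [7] and Junnila [13] proved M₃ ⇒ M₂. The remaining question is the M₃ ⇒ M₁ problem, surveyed in [8].

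**Previous results.** A stratifiable space is known to be M₁ in each of the following cases.

- Every point has a closure-preserving open local base (Itō [12]).
- The space is a μ-space (Mizokami, and Junnila–Mizokami; see [8]).
- The space is sequential (Mizokami–Shimane [15]) or, more generally, WAP (Mizokami–Shimane–Kitamura [16]; see [8]).

Here *WAP* means that every non-closed set $A$ has a subset $B$ with $|\overline B\setminus A|=1$.

Gartside and Reznichenko [6] proved that the space $C_k(Z)$ of continuous real functions, with the compact-open topology, is stratifiable for every Polish space $Z$. This made $C_k(\omega^\omega)$ the main candidate for a counterexample. Gruenhage and Tamano [9] proved that $C_k(Z)$ is M₁ when $Z$ is Polish and σ-compact.

Chen and Wang announced a stratifiable non-M₁ space in a 2018 preprint [5]. I have not verified their argument and know of no published version. The problem is still described as open in August 2026 [14]. The present paper is independent of [5], and Theorem A is stronger than the statement announced there.

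**New results.** A network $\mathcal N$ is a *Pytkeev network* if, whenever $A$ accumulates at $x$ and $U$ is a neighbourhood of $x$, some $N\in\mathcal N$ lies in $U$ and contains infinitely many points of $A$. A regular space with a countable Pytkeev network has the strong Pytkeev property and is an ℵ₀-space [1, 2]. In particular, it is hereditarily separable and hereditarily Lindelöf.

**Theorem A.** *There is a stratifiable space $X$ with a countable Pytkeev network that has the following property. For every σ-closure-preserving family $\mathcal U$ of nonempty open sets, every point of $X$ has a neighbourhood containing no member of $\mathcal U$.*

*In particular, $X$ has no σ-closure-preserving π-base, no point has a σ-closure-preserving open local base, and $X$ is not M₁.*

Sequential ℵ₀-spaces have countable Pytkeev networks [1]. Theorem A shows that the Mizokami–Shimane theorem does not extend to this larger class.

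Heath and Junnila [10] proved that every stratifiable space is the image of an M₁-space under a perfect retraction. This gives the following consequence.

**Corollary.** *Closed subspaces and perfect images of M₁-spaces need not be M₁.*

**Theorem B.** *For every Polish space $Z$, every subspace of $C_k(Z)$ is WAP and M₁.*

**Method.** Our argument resembles the diagonal method of Banakh and Leiderman [2]. They choose a witness against each member of a countable family, while keeping the set of witnesses finite on each relevant piece [2, Proposition 1.4 and Theorem 2.2]. They also build a sequence escaping the translates of the nowhere dense members of a network [2, Theorem 5.7].

Our network consists of translates in a space of words. In Section 4 the diagonal set defines a neighbourhood, and an escaping sequence shows that no member of $\mathcal U$ fits inside it. Theorem B starts from the covering argument in [2, Theorem 2.2].

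Apart from elementary facts about ultrafilters, the proof of Theorem A is self-contained.

## 2. A topology on finite words

A *letter* is a positive integer $a$. Its *level* is the exponent of 2 in $a$. Every level contains infinitely many letters, and a letter of level $n$ is at least $2^n$.

Let $S$ be the monoid of finite words, including the empty word $\varnothing$. For $n\in\omega$ put
$$S_n=\{w\in S:\text{all letters of $w$ have level}\ge n\},\qquad S_n^*=S_n\setminus S_{n+1}.$$
Write $u\preceq v$ if $u$ is a prefix of $v$, and put $u^{-1}A=\{w:uw\in A\}$. A *tree at $q$* is a set $V$ with $q\in V\subseteq qS$ such that $q\preceq u\preceq v\in V$ implies $u\in V$.

For $f:S\to\omega$, let $A_f$ be the set of words $w$ such that $a>f(u)$ whenever $a$ is a letter and $ua\preceq w$.

**Lemma 1.** *There is an ultrafilter $p$ on $S$ such that:*

- **(U1)** $S_1\notin p$.
- **(U2)** $A_f\in p$ *for every $f$.*
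- **(U3)** *If $n\ge1$ and $v^{-1}A\in p$ for all $v\in S_n^*$, then $A\in p$.*

*Proof.* We use the usual multiplication on $\beta S$:
$$A\in\xi\eta\iff\{v:v^{-1}A\in\eta\}\in\xi .$$
It is associative, and $\xi\mapsto\xi\eta$ is continuous for each $\eta$ [11]. Put
$$H_n=\{\xi:S_n\cap A_f\in\xi\text{ for all }f\},\qquad I_n=\{\xi\in H_n:S_n^*\in\xi\}.$$
These sets are compact. They are nonempty because $A_f\cap A_g=A_{\max(f,g)}$ and each $S_n^*\cap A_f$ contains a one-letter word.

If $v\in S_n\cap A_f$ and $g(u)=f(vu)$, then $v^{-1}(S_n^*\cap A_f)\supseteq S_n^*\cap A_g$. Hence $H_nI_n\subseteq I_n$.

Put $Y_0=I_0$. Since $H_n\subseteq H_{n-1}$, Zorn's lemma lets us choose recursively, for $n\ge1$, a minimal nonempty compact set $Y_n\subseteq Y_{n-1}$ with $H_nY_n\subseteq Y_n$. Take $p\in\bigcap_nY_n$. Then (U1) and (U2) hold.

For $n\geq1$, the set $I_np$ is a nonempty compact $H_n$-invariant subset of $Y_n$, so it equals $Y_n$. Thus $p=\xi p$ for some $\xi\in I_n$, which gives (U3). ∎

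Fix such a $p$. Call a family $\mathcal O$ of subsets of $S$ *admissible* if the following hold whenever $q\in O\in\mathcal O$.

- **(A1)** $qS_m\subseteq O$ for some $m\in\omega$.
- **(A2)** $q^{-1}O\in p$.
- **(A3)** For every $n\in\omega$ there is a tree $V\in\mathcal O$ at $q$, with $V\subseteq O$, such that:
  - **(a)** $(V\setminus qS_n)S_{n+1}\subseteq O$;
  - **(b)** if $v,va\in V$, where $a$ is a letter, then $va'\in O$ for all but finitely many letters $a'$ of the same level as $a$.

Let $\tau$ be the union of all admissible families. It is the largest admissible family. The family of unions of members of $\tau$ is admissible. So is the family of intersections of two members, as one sees by intersecting the witnessing trees. So is $\{qS:q\in S\}$. Therefore $\tau$ is a topology on $S$ in which every $qS$ is open.

**Lemma 2.** *Let $O\in\tau$, $q\in S$ and $n\in\omega$.*

1. *If $O\subseteq qS_1$, then $O$ is empty.*
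2. *If $qS_n\subseteq O$, there is a tree $V\in\tau$ at $q$ with $qS_n\subseteq V$ and $VS_{n+1}\subseteq O$.*
3. *If $qS_n^*\subseteq O$, then $O\cup qS_n\in\tau$.*

*Proof.* (1) For $r\in O$ we would have $r^{-1}O\subseteq S_1$, contrary to (A2) and (U1).

(2) For each $v\in qS_n$, choose $V_v$ by (A3) for $(O,v,n)$, and let $V=\bigcup_vV_v$. If $w\in V_v\setminus vS_n$, then $wS_{n+1}\subseteq O$ by (a). If $w\in vS_n$, then $wS_{n+1}\subseteq qS_n\subseteq O$.

(3) This is clear for $n=0$, so fix $n\ge1$. We show that
$$\mathcal O=\tau\cup\{O\cup qS_n:\ O\in\tau,\ q\in S,\ qS_n^*\subseteq O\}$$
is admissible. It suffices to check the conditions for $O\cup qS_n$ at a point $r\in qS_n$. Note that $rS_n\subseteq qS_n$ and $rS_n^*\subseteq O$. The first inclusion gives (A1). The second gives $v^{-1}(r^{-1}O)\in p$ for all $v\in S_n^*$, so (A2) follows from (U3).

To check (A3) for an integer $k$, put $k'=\min(k,n)$. For each $u\in rS_n^*$, choose $V_u\in\tau$ by (A3) for $(O,u,k')$. Then
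$$V=rS_n\cup\bigcup_uV_u$$
is a tree at $r$, belongs to $\mathcal O$, and lies in $O\cup qS_n$.

For (a), let $w\in V\setminus rS_k$. If $w\in rS_n$, then $k>n$ and $wS_{k+1}\subseteq rS_n$. Otherwise $w\notin rS_{k'}$, so $w\in V_u\setminus uS_{k'}$ for some $u$. Then $wS_{k+1}\subseteq wS_{k'+1}\subseteq O$.

For (b), let $v,va\in V$. If $va\in rS_n$, then $va'\in rS_n$ for every $a'$ of the same level. Otherwise $v$ and $va$ lie in the same $V_u$, and (b) for $V_u$ applies. ∎

We next construct many open sets. Call a set $E\subseteq S\setminus\{\varnothing\}$ *sparse* if each of its words ends in a letter of positive level, and for each $u\in S$ at most one letter $a$ satisfies $ua\in E$.

Let $t_n(v)$ be the sum of all letters of $v$ up to and including its last letter of level less than $n$. Put $t_n(v)=0$ if there is no such letter. Set
$$\delta_n(v)=2^{-n-t_n(v)}.$$
We shall use two immediate facts:
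$$\delta_n(vw)=\delta_n(v)\quad\text{if }w\in S_n,\tag{1}$$
$$\delta_n(v)\le2^{-a}\quad\text{if }qa\preceq v\text{ and }v\notin qS_n.\tag{2}$$

For sparse $E$, define $\varphi=\varphi_E:S\to[0,\infty)$ by recursion on length. Put $\varphi(\varnothing)=0$, and put $\varphi(va)=\varphi(v)$ if $va\notin E$. For $e\in E$ put
$$\varphi(e)=\min\{\varphi(u)+\delta_m(u):\ u\prec e,\ m\in\omega,\ e\in uS_{m+1}\}.\tag{3}$$
The minimum is over a finite nonempty set, since the last letter of $e$ has finite positive level.

Induction on the length of $w$ gives
$$\varphi(uw)\le\varphi(u)+\delta_m(u)\quad\text{for all }w\in S_{m+1}.\tag{4}$$
By (4), if $e=va$, every term in (3) is at least $\varphi(v)$. Hence $\varphi$ is nondecreasing with respect to $\preceq$.

**Lemma 3.** *For sparse $E$, $q\in S$, $k\ge1$ and $c>\varphi(q)$, the set*
$$G(q,k,c)=\{q\}\cup\{v:\ \varphi(v)<c\text{ and }qa\preceq v\text{ for some letter }a\ge k\}$$
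*belongs to $\tau$. In particular, $\{v:\varphi(v)<c\}\in\tau$ for every $c>0$.*

*Proof.* We show that these trees form an admissible family. If $r\in G=G(q,k,c)$, then $G(r,k,c)\subseteq G$. So it suffices to check the conditions at $q$. Choose $j\ge k$ with $\varphi(q)+2^{1-j}<c$.

By (4), $qS_{j+1}\subseteq G$. This is (A1).

Choose $f\ge k$ such that $f(u)\ge a$ whenever $qua\in E$. For $w\in A_f$ we have $\varphi(qw)=\varphi(q)$ and $qw\in G$. This gives (A2).

For (A3), take $V=G(q,j,\varphi(q)+2^{-j})$. If $v\in V\setminus qS_n$ and $w\in S_{n+1}$, then (2) and (4) give
$$\varphi(vw)\le\varphi(v)+2^{-j}<c.$$
This proves (a). Finally, if $v\in V$, then $va'\in G$ whenever $a'\ge k$ and $va'\notin E$. This proves (b). ∎

## 3. The space X

Let $X$ consist of $S$ together with all infinite words whose levels tend to infinity. Let $N(q,n)$ be the set of $x\in X$ that extend $q\in S$ and in which every letter after $q$ has level at least $n$. For each $x\in X$ and each $n$, all sufficiently long finite prefixes $q$ of $x$ satisfy $x\in N(q,n)$. For finite $x$, this means taking $q=x$.

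For $O\in\tau$ put
$$\widehat O=\bigcup\{N(q,n):qS_n\subseteq O\}.$$
By (A1), $\widehat O\cap S=O$. If $x\in N(q,n)\cap N(r,m)$ with $q\preceq r$, and $k=\max(n,m)$, then $x\in N(r,k)$ and $rS_k\subseteq qS_n\cap rS_m$. Hence $\widehat{O\cap O'}=\widehat O\cap\widehat{O'}$.

Give $X$ the topology with base $\{\widehat O:O\in\tau\}$. The following facts are immediate.

- $(S,\tau)$ is a dense subspace of $X$.
- The sets $N(q,n)$ form a countable network.
- Every infinite word in $X$ is the limit of its finite prefixes.

Each *cone* $N(q,0)=\widehat{qS}$ is open. It is also closed. Indeed, if a prefix of $x$ is incomparable with $q$, then $x$ lies in a cone disjoint from $N(q,0)$. If $x$ is a proper prefix of $q$, use the neighbourhood $\widehat{G(x,k,1)}$ with $E$ empty and $k$ large. Cones separate points, so $X$ is Hausdorff.

For a tree $T$ at $q$, let $[T]$ be the set of $x\in N(q,0)$ all of whose finite prefixes extending $q$ lie in $T$. This set is closed, because its complement in $N(q,0)$ is a union of cones. If $T\in\tau$, then $\widehat T\subseteq[T]$.

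**Proposition 4.** *$X$ is an M₂-space, and hence is stratifiable.*

*Proof.* Let
$$\mathcal B_{q,n}=\{[T]:T\text{ is a tree at $q$ and }TS_n=T\}.$$
For such a tree,
$$[T]=\bigcup_{r\in T}N(r,n).\tag{5}$$
Thus the union of any nonempty subfamily of $\mathcal B_{q,n}$ again belongs to $\mathcal B_{q,n}$. So $\mathcal B_{q,n}$ is a closure-preserving family of closed sets.

Let $x\in\widehat O$, say $x\in N(q,n)$ with $qS_n\subseteq O$. Take $V$ from Lemma 2(2), and put $T=VS_{n+1}\subseteq O$. Then $[T]\in\mathcal B_{q,n+1}$, and (5) gives
$$x\in\widehat V\subseteq[T]\subseteq\widehat O .$$
Hence $X$ is regular, and $\bigcup_{q,n}\mathcal B_{q,n}$ is a σ-closure-preserving quasi-base. ∎

## 4. X has no σ-closure-preserving π-base

First we show that in a regular closed set one can always move forward at any prescribed level.

**Lemma 5.** *Let $U\subseteq X$ be open, $B=\overline U$ and $R=B\cap S$. For all $q\in S$ and $n\in\omega$:*

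- **(R1)** *If $q\in R$, then $R\cap qS_n^*\neq\emptyset$.*
- **(R2)** *If $B\cap N(q,n)\ne\emptyset$, then $R\cap qS_n\neq\emptyset$.*

*Proof.* Put $O=S\setminus B\in\tau$.

Suppose (R1) fails. By Lemma 2(3), $G=O\cup qS_n$ is an open neighbourhood of $q$ in $S$. Since $q\in\overline U$ and $S$ is dense, $G\cap U$ is a nonempty member of $\tau$. But it lies in $qS_{n+1}\subseteq qS_1$, contrary to Lemma 2(1).

For (R2), the open set $\widehat O\cap U$ misses $S$, so it is empty. Therefore $\widehat O\cap B=\emptyset$. If $qS_n\subseteq O$, then $N(q,n)\subseteq\widehat O$ misses $B$. ∎

The next proposition is the diagonal argument.

**Proposition 6.** *Let $\mathcal F$ be a countable family of subsets of $X$. There is a sparse set $E$ such that $\varphi_E$ is unbounded on $B\cap S$ for every nonempty regular closed set $B$ that is a union of members of $\mathcal F$.*

*Proof.* **Step 1: the diagonal set.** For $F\in\mathcal F$, $q\in S$ and $n\in\omega$, let $D(F,q,n)$ be the set of $u\in qS_{n+1}$ for which some letter $a$ of level exactly $n+1$ satisfies
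$$F\cap N(ua,n+1)\ne\emptyset.$$
Enumerate the triples for which $D(F,q,n)$ is infinite. For each, choose $u\in D(F,q,n)$ different from all earlier choices, and choose a corresponding letter $a$. The resulting words $ua$ form a sparse set $E$. Put $\varphi=\varphi_E$.

Let $B=\bigcup_{n\in\omega}F_n$ be nonempty and regular closed, with $F_n\in\mathcal F$ and repetitions allowed. Suppose that $\varphi$ is bounded on $R=B\cap S$.

**Step 2: a dichotomy.** For each $q\in R$ and $n\in\omega$, at least one of the following holds.

- **(I)** There is $r\in R\cap qS_{n+1}$ with $F_n\cap N(r,n+1)=\emptyset$.
- **(II)** There are $e\in E\cap qS_{n+1}$, ending in a letter of level $n+1$, and $r\in R\cap eS_{n+1}$.

Suppose (I) fails. By (R1), choose $r_0=q$ and $r_{j+1}\in R\cap r_jS_{n+1}^*$ for $j\in\omega$. For each $j$ there are a word $u_j$ and a letter $a_j$ of level $n+1$ with
$$r_j\preceq u_j\prec u_ja_j\preceq r_{j+1}.$$
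The set $F_n$ meets $N(r_{j+1},n+1)\subseteq N(u_ja_j,n+1)$. So $D(F_n,q,n)$ contains every $u_j$ and is infinite.

Let $e\in E$ be the word chosen for the triple $(F_n,q,n)$. Then $F_n$, and hence $B$, meets $N(e,n+1)$. Now (R2) gives (II).

**Step 3: the escaping sequence.** We construct $q_0\prec q_1\prec\cdots$ in $R$, starting from any $q_0\in R$. Given $q_i$, let $n_i$ be the least $n\le i$ such that $F_n\cap N(q_i,n+1)\neq\emptyset$. If there is none, put $n_i=i$. Apply Step 2 to $(q_i,n_i)$.

If (I) holds, take its witness $r$, put $m_i=n_i+1$, and say that stage $i$ has type I.

Otherwise say that it has type II, and take witnesses $e_i$ and $r$ for (II). By (3), there are $v_i\prec e_i$ and $m_i\in\omega$ with
$$e_i\in v_iS_{m_i+1},\qquad\varphi(e_i)=\varphi(v_i)+\delta_{m_i}(v_i).\tag{6}$$
The last letter of $e_i$ has level $n_i+1$, so $m_i\le n_i$.

In both cases use (R1) to choose $q_{i+1}\in R\cap rS_{m_i}^*$. Then
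$$q_{i+1}\in q_iS_{m_i}^*\qquad\text{and}\qquad m_i\le n_i+1.\tag{7}$$

**Step 4: $m_i\to\infty$.** Suppose instead that $m=\liminf m_i$ is finite. Choose $i_0$ with $m_i\ge m$ for all $i\ge i_0$. Then $q_j\in q_iS_m$ whenever $j\ge i\ge i_0$.

Suppose a stage $i\ge i_0$ has type I and $m_i=m$. Then $n_i=m-1$, and $F_{m-1}\cap N(q_j,m)=\emptyset$ for all $j>i$. Hence $n_j\ne m-1$ for all large $j$. So only finitely many type I stages have $m_i=m$.

Consequently, infinitely many type II stages $i\geq i_0$ have $m_i=m$. Let $i<j$ be two of them. We have
$$e_i\preceq q_{i+1}\preceq q_j\preceq e_j.$$
The part of $q_{i+1}$ after $e_i$ contains a letter of level $m$. By (6), the part of $e_j$ after $v_j$ contains none. Thus $e_i\preceq v_j$, and $v_j\in q_{i_0}S_m$. By (6), (1) and the monotonicity of $\varphi$,
$$\varphi(e_j)=\varphi(v_j)+\delta_m(v_j)\ge\varphi(e_i)+\delta_m(q_{i_0}).$$
The increment $\delta_m(q_{i_0})$ is a fixed positive number. Since $\varphi(q_{j+1})\ge\varphi(e_j)$, this contradicts the boundedness of $\varphi$ on $R$.

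**Step 5: the limit.** By Step 4 and (7), the infinite word $b=\bigcup_iq_i$ belongs to $X$, and $n_i\to\infty$. Since $q_i\to b$ and $B$ is closed, $b\in F_n$ for some $n$. For all large $i$ we have $b\in N(q_i,n+1)$, and therefore $n_i\le n$. This is a contradiction. ∎

**Proposition 7.** *If $\mathcal U$ is a σ-closure-preserving family of nonempty open subsets of $X$, then every point has a neighbourhood containing no member of $\mathcal U$.*

*Proof.* Write $\mathcal U=\bigcup_k\mathcal U_k$ with each $\mathcal U_k$ closure-preserving. We first use a standard decomposition, which goes back to Siwiec and Nagata [17]. For $x\in X$, the set
$$g_k(x)=X\setminus\bigcup\{\overline U:U\in\mathcal U_k,\ x\notin\overline U\}$$
is an open neighbourhood of $x$. Let $\mathcal F$ be the countable family of sets
$$F(k,q,n)=\{x\in N(q,n):N(q,n)\subseteq g_k(x)\}.$$
For each fixed $k$, these sets cover $X$.

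If $x,y\in F(k,q,n)$, then $x\in g_k(y)$. So for $U\in\mathcal U_k$, the relation $x\in\overline U$ implies $y\in\overline U$. Hence the closure of each member of $\mathcal U$ is a union of members of $\mathcal F$.

Take $E$ from Proposition 6. For $c>0$ put $O_c=\{v:\varphi_E(v)<c\}$, which is open in $S$ by Lemma 3. Every $x\in X$ lies in some $N(q,1)$, and $\varphi_E$ is bounded on $qS_1$ by (4). Thus $x\in\widehat{O_c}$ for some $c$.

Choose a neighbourhood $W$ of $x$ with $\overline W\subseteq\widehat{O_c}$. If $W$ contained some $U\in\mathcal U$, then $\varphi_E$ would be bounded on $\overline U\cap S$, contrary to Proposition 6. ∎

## 5. X has a countable Pytkeev network

A *fan* is a set consisting either of a single word, or of all words $va$ where $v$ is fixed and $a$ ranges over the letters of one fixed level above a fixed bound. There are countably many fans.

Put $S_\infty=\{\varnothing\}$. A *block* is a set $PS_m$, where $P$ is a fan and $m\in\omega\cup\{\infty\}$. A set $C\subseteq S$ is *thin in $O$* if it has finite intersection with every block contained in $O$.

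**Lemma 8.** *If $O\in\tau$ and $C$ is thin in $O$, then $O\setminus CS\in\tau$.*

*Proof.* We show that the family of all such sets $O\setminus CS$ is admissible. Let $r\in O\setminus CS$. Then no prefix of $r$ lies in $C$.

*(A1).* Some $rS_m$, with $m$ finite, lies in $O$ and so meets $C$ in a finite set. Increasing $m$, we can make it miss $C$. It then misses $CS$.

Now fix $n$, and take $V\in\tau$ from (A3) for $(O,r,n)$.

*(A2).* For each $v\in V$, only finitely many letters $a$ satisfy $va\in V\cap C$. For all sufficiently high levels together, this follows from (A1) at $v$ and thinness. For each of the finitely many other levels, it follows from (b) and thinness.

So there is $f$ with $f(u)\ge a$ whenever $rua\in V\cap C$. The set $A_f\cap r^{-1}V$ belongs to $p$ and is contained in $r^{-1}(O\setminus CS)$.

*(A3).* Put
$$C'=(C\cap V)\cup\{v\in V\setminus rS_n:\ vS_{n+1}\cap C\neq\emptyset\}.$$
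We claim that $C'$ is thin in $V$. Let $Q=PS_m\subseteq V$ be a block. If $Q\subseteq rS_n$, then $Q\cap C'=Q\cap C$ is finite.

Otherwise the block $QS_{n+1}=PS_{\min(m,n+1)}$ lies in $O$. For $m\le n+1$ this is clear. For $m>n+1$, the fan $P\subseteq rS$ is not contained in $rS_n$, so it is disjoint from $rS_n$, and (a) applies. Every point of $Q\cap C'$ is a prefix of a point of the finite set $QS_{n+1}\cap C$. This proves the claim.

Thus $V'=V\setminus C'S$ belongs to our family. It is a tree at $r$ contained in $O\setminus CS$. By the definition of $C'$, it satisfies (a) for $O\setminus CS$.

For (b), let $v,va\in V'$. The words $va'$, with $a'$ sufficiently large and of the same level as $a$, form a block in $O$. All but finitely many of them lie outside $C$. Since $v\notin CS$, these also lie outside $CS$. ∎

**Proposition 9.** *The sets $N(P,m)=\bigcup_{v\in P}N(v,m)$, where $P$ is a fan and $m\in\omega$, form a countable Pytkeev network for $X$.*

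*Proof.* These sets include the network of Section 3. Let $x\in N(q,n)$, where $qS_n\subseteq O\in\tau$. Suppose that $A\subseteq X$ has finite intersection with every $N(P,m)$ contained in $\widehat O$. We must show that $A$ does not accumulate at $x$.

Take $V$ from Lemma 2(2). For each $y\in(A\cap\widehat V)\setminus N(q,n)$, choose a finite word $y'$ with $q\preceq y'$ and $y\in N(y',n+1)$. Then $y'\in V\setminus qS_n$. Let $C$ be the set of these words $y'$.

Let $PS_m\subseteq V$ be a block, and put $m'=\min(m,n+1)$. Then $PS_{m'}\subseteq O$, so $N(P,m')\subseteq\widehat O$. The set $N(P,m')$ contains every $y$ with $y'\in PS_m$, and it meets $A$ in a finite set. Hence $C$ is thin in $V$.

By Lemma 8, $V'=V\setminus CS$ is an open tree at $q$. It contains $qS_n$, so $\widehat{V'}$ is a neighbourhood of $x$. Since $\widehat{V'}\subseteq\widehat V\cap[V']$, we have
$$A\cap\widehat{V'}\subseteq A\cap N(q,n).$$
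The set on the right is finite. ∎

Propositions 4, 7 and 9 prove **Theorem A**.

## 6. Proof of Theorem B

Let $Z$ be a nonempty Polish space. By [6], $C_k(Z)$ is stratifiable, and therefore so are its subspaces. Stratifiable WAP spaces are M₁ [16; see 8]. So it suffices to prove that every subspace of $C_k(Z)$ is WAP.

Fix a complete compatible metric $d$ and a dense sequence $(z_i)$ in $Z$. The map $\iota(f)=(f(z_i))_i$ is a continuous injection of $C_k(Z)$ into the compact space $K=[-\infty,\infty]^\omega$. Fix a compatible metric on $K$.

**Lemma 10.** *If $A\subseteq C_k(Z)$ and $0\in\overline A$, there is $B\subseteq A$ such that $0\in\overline B$ and $\iota(B)$ has countable closure in $K$.*

*Proof.* For a nonempty finite or infinite sequence $s$ in $\omega$, put
$$Z_s=\bigcap_{k<|s|}\ \bigcup_{i\le s(k)}\{z:d(z,z_i)\le2^{-k}\},\qquad D_s=\{f:|f|\le2^{-s(0)}\text{ on }Z_s\}.$$
For $\alpha\in\omega^\omega$ the set $Z_\alpha$ is compact, and every compact subset of $Z$ lies in some $Z_\alpha$. Thus the sets $D_\alpha$ form a neighbourhood base at $0$. Moreover, $D_\beta\subseteq D_\alpha$ when $\alpha\le\beta$ coordinatewise, and $D_{\alpha|n}\subseteq D_\alpha$ for $n\ge1$.

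Every open set containing $Z_\alpha$ contains some $Z_{\alpha|n}$. Indeed, any sequence of points $x_n\in Z_{\alpha|n}$ is totally bounded and has a cluster point in $Z_\alpha$. So, as in [2, Theorem 2.2], the sets $D_{\alpha|n}$ cover a neighbourhood of $0$, namely $\{f:|f|<2^{-\alpha(0)}\text{ on }Z_\alpha\}$. Hence
$$\text{for every }\alpha\in\omega^\omega\text{ there is }n\ge1\text{ with }A\cap D_{\alpha|n}\neq\emptyset.\tag{8}$$

Call a finite sequence $s$ *good* if there is $y\in K$ such that, for every $\varepsilon>0$, some $B\subseteq A$ has both of the following properties:

- $\iota(B)$ has countable closure and lies in the $\varepsilon$-ball about $y$;
- $B$ meets $D_\alpha$ for every $\alpha\in\omega^\omega$ extending $s$.

If $s$ is nonempty and $A$ meets $D_s$, then $s$ is good, as witnessed by a singleton.

Suppose that every one-term extension $s^\frown j$ is good, with centre $y_j$. Choose $j_1<j_2<\cdots$ and $y\in K$ such that $y_{j_i}$ is within $2^{-i}$ of $y$. Take a witness $B_i$ for $s^\frown j_i$ and $\varepsilon=2^{-i}$.

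For any $i_0$, the set $B=\bigcup_{i\ge i_0}B_i$ has image within $2^{1-i_0}$ of $y$. The closure of this image lies in the countable set $\{y\}\cup\bigcup_i\overline{\iota(B_i)}$. Given $\alpha$ extending $s$, raise its coordinate $\alpha(|s|)$ to some $j_i$ with $i\ge i_0$, obtaining $\beta\ge\alpha$. Then $B_i$ meets $D_\beta\subseteq D_\alpha$. So $s$ is good.

If the empty sequence were not good, we could therefore construct $\alpha\in\omega^\omega$ with no good initial segment. This would contradict (8). So the empty sequence is good, which proves the lemma. ∎

Now let $A$ be a non-closed subset of a subspace $Y\subseteq C_k(Z)$. After a translation, we may assume that $0\in\operatorname{cl}_YA\setminus A$. Take $B$ from Lemma 10.

The nonempty set $L=\operatorname{cl}_YB\setminus A$ maps continuously and injectively into a countable compact metric space. Such a space is scattered, so $L$ has an isolated point $g$. Choose a closed neighbourhood $W$ of $g$ in $Y$ with $W\cap L=\{g\}$. Then
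$$\operatorname{cl}_Y(B\cap W)\setminus A=\{g\}.$$
Thus $Y$ is WAP, and Theorem B follows. ∎

## References

For the basic theory of stratifiable spaces, see [3, 4].

1. T. Banakh, *𝔓₀-spaces*, Topology Appl. 195 (2015), 151–173.
2. T. Banakh and A. Leiderman, *The strong Pytkeev property in topological spaces*, arXiv preprint, December 2014. Statement numbers refer to this version.
3. C. J. R. Borges, *On stratifiable spaces*, Pacific J. Math. 17 (1966), 1–16.
4. J. G. Ceder, *Some generalizations of metric spaces*, Pacific J. Math. 11 (1961), 105–125.
5. H. Chen and B. Wang, *A negative answer to the problem: are stratifiable spaces M₁?*, arXiv:1809.03763.
6. P. M. Gartside and E. A. Reznichenko, *Near metric properties of function spaces*, Fund. Math. 164 (2000), 97–114.
7. G. Gruenhage, *Stratifiable spaces are M₂*, Topology Proc. 1 (1976), 221–226.
8. G. Gruenhage, *Are stratifiable spaces M₁?*, in: Open Problems in Topology II, Elsevier, 2007.
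9. G. Gruenhage and K. Tamano, *If X is σ-compact Polish, then $C_k(X)$ has a σ-closure-preserving base*, Topology Appl. 151 (2005), 99–106.
10. R. W. Heath and H. J. K. Junnila, *Stratifiable spaces as subspaces and continuous images of M₁-spaces*, Proc. Amer. Math. Soc. 83 (1981), 146–148.
11. N. Hindman and D. Strauss, *Algebra in the Stone–Čech Compactification*, de Gruyter, 1998.
12. M. Itō, *M₃-spaces whose every point has a closure preserving outer base are M₁*, Topology Appl. 19 (1985), 65–69.
13. H. J. K. Junnila, *Neighbornets*, Pacific J. Math. 76 (1978), 83–108.
14. I. M. Leibo, *Coincidence of dimensions for stratifiable spaces*, arXiv:2608.21257. Cited only for the status of the problem.
15. T. Mizokami and N. Shimane, *On the M₃ versus M₁ problem*, Topology Appl. 105 (2000), 1–13.
16. T. Mizokami, N. Shimane and Y. Kitamura, *A characterization of a certain subclass of M₁-spaces*, JP J. Geom. Topol. 1 (2001), 37–51.
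17. F. Siwiec and J. Nagata, *A note on nets and metrization*, Proc. Japan Acad. 44 (1968), 623–627.
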